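\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\C}{{\mathcal C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\begin{document}
\title{Lower bounds for real nodal curves: the hyperboloid and the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be any Severi degree of $\CC P^1\times\CC P^1$. We prove that for every generic configuration of real points, at least $\frac12N^c$ of the $N$ nodal curves through these points are real, where $c>0$ is an absolute constant. The exponent is at least $\frac12-o(1)$ when the number of nodes is negligible compared with the dimension of the linear system. The latter bound also holds for plane curves of degree $d$ with at most $d^{4/3}/14$ nodes.

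Welschinger's signs, which do not give an invariant in positive genus, are replaced by matrices of small rank over $\FF_2$ whose sum is the identity. Pairs of conjugate points are allowed in this formula.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be $\CC P^1\times \CC P^1$ or $\CC P^2$, let $D$ be an ample divisor class on $X$, and let $\omega$ be a generic configuration of $\dim|D|-\delta$ points of $X$. The set $\C(\omega)$ of reduced, possibly reducible, curves in $|D|$ which have $\delta$ nodes and contain $\omega$ is finite. Its cardinality $N^\delta(D)$ is called a \textit{Severi degree}. These numbers were computed by Caporaso and Harris \cite{CH} and by Vakil \cite{Vak}. They can also be obtained by counting tropical curves \cite{Mik} or floor diagrams \cite{BM}.

When $\omega$ is invariant under complex conjugation, one would like to bound from below the number $R^\delta(D,\omega)$ of real curves in $\C(\omega)$, whatever the position of the points. For irreducible rational curves, Welschinger's invariants \cite{Wel} give such a bound. Itenberg, Kharlamov and Shustin proved that, for real points, it is a positive power of the complex count \cite{IKS1}, and then that both have the same logarithmic growth \cite{IKS2}.

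In positive genus Welschinger's count depends on $\omega$, and the problem was left open in \cite{IKS1}. For $\delta=1$ a lower bound comes from the Euler characteristic of a pencil \cite{DK,IKS1}. Tropical Welschinger invariants give bounds in every genus, but only for configurations close to the tropical limit \cite{IKS3,SS}. Shustin's invariants \cite{Sh} apply to all generic configurations of the appropriate type, but they require a surface with disconnected real part.

This paper gives bounds which hold for all generic configurations and are uniform in the number of nodes. Assume that all points of $\omega$ are real. On the \textit{hyperboloid} $\CC P^1\times\CC P^1$, we prove that there is an absolute constant $c>0$ such that
$$R^\delta(D,\omega)\ge \tfrac12\, N^\delta(D)^{c}$$
for all $D$ and all $\delta$ (Theorem \ref{power}). The heart of the matter is the range $\delta=o(D^2)$, where we obtain
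$$R^\delta(D,\omega)\ge N^\delta(D)^{\frac12-o(1)}$$
(Theorem \ref{sqrt}). This second bound also holds in the plane for $\delta\le d^{4/3}/14$, and it is achieved by curves all of whose nodes are real crossings. As in the definition of Severi degrees, reducible curves are counted. What we can and cannot say about irreducible ones is explained in Corollary \ref{irr} and section \ref{further}.

To each real curve of $\C(\omega)$ we attach a matrix over $\FF_2$, and we prove that these matrices add up to the identity (Theorem \ref{identity}). Each of them has small rank, so there must be many curves (Theorem \ref{bound}). The identity is proved by an induction on chains, as in the combinatorial proofs of the Borsuk--Ulam theorem \cite{Fan}. The principle that topology forces a family of hypersurfaces to have many members with several singular points is due to Gromov \cite{Gro}. Ranks are estimated with the polynomial partitions of Guth and Katz \cite{GK}.

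\vspace{2ex}

Section \ref{conv} fixes the terminology. In section \ref{mult} we define the matrices and state Theorems \ref{identity} and \ref{bound}. Section \ref{severi} contains what we need about Severi varieties, and the two theorems are proved in section \ref{proofs}. We compare real and complex counts in section \ref{appl}, with the help of floor diagrams. Section \ref{further} lists what remains open.

\section{Conventions}\label{conv}

\subsection{Surfaces and configurations}
The surface $X$ carries its tautological real structure, so $\RR X$ is a torus or $\RR P^2$. We denote by $K$ the canonical class. The class $D$ is a bidegree $(a,b)$ with $a,b\ge1$, and then $D^2=2ab$, or a degree $d$, and then $D^2=d^2$. A \textit{fiber} is a curve of bidegree $(1,0)$ or $(0,1)$. We write equations of curves as polynomials $f(x,y)$ on the affine chart $\CC^2$.

The configuration $\omega$ lies in $\CC^2$ and is invariant under conjugation. The number of real curves in $\C(\omega)$, and the types of their nodes, are locally constant outside a proper Zariski closed set of configurations. \textit{We may and do assume that the coordinates of the points of $\omega$ are algebraically independent over $\QQ$.} For $Q\subset\omega$, we denote by $\Lambda_Q\subset|D|$ the linear system of curves containing $Q$.

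\subsection{Real curves}
The \textit{cogenus} of a reduced curve is the sum of the $\delta$-invariants of its singular points. A curve is \textit{$k$-nodal} if it has $k$ nodes and no other singular point. A real node is \textit{hyperbolic} if its two branches are real, and \textit{isolated} otherwise.

A \textit{circle} of a real reduced curve $C$ is a connected component $\gamma$ of the real part of the normalization of $C$, together with its map to $\RR X$. If $C$ is nodal, the preimages of its $h$ hyperbolic nodes cut the circles which contain them into $2h$ open arcs, the \textit{edges} of $C$. The remaining circles are \textit{free}.

In the plane, a circle is \textit{even} or \textit{odd} according to its class in $H_1(\RR P^2;\FF_2)$. For $p\in\RR^2$ which is not a singular point of $C$, and for an oriented circle $\gamma$, we denote by $\deg_p\gamma\in\ZZ$ the degree of the projection $\gamma\to\RR P^1$ from $p$. It has the parity of $\gamma$ if $p\notin\gamma$, and the opposite parity if $p\in\gamma$.

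On the hyperboloid, we use $\deg_p\gamma$ only when $\gamma$ is null-homologous over $\ZZ$ and $p\in\gamma$ is a non-singular point of $C$. It is defined in the same way, after lifting the pair $(\gamma,p)$ to the universal cover $\RR^2$ of the torus. It is odd.

In both cases $\deg_p\gamma$ changes by $\pm2$ when an arc of $\gamma$ (of its lift, on the hyperboloid) sweeps across the point.

\section{Matrix multiplicities}\label{mult}

In this section we fix $\delta\ge1$ and $\omega$.

\subsection{The matrix of an equation}

\begin{defi}
A block is a non-empty totally ordered set $B$ of real points of $\omega$. If $X=\CC P^2$, we require $|B|\ge5\sqrt\delta$. A real reduced curve in $|D|$ is $B$-regular if its cogenus is at most $\delta$ and all points of $B$ are non-singular points of it.
\end{defi}

Let $C$ be $B$-regular. Its circles partition $B$ into subsets $B_\gamma$. The \textit{first point} of $\gamma$ is the smallest element of $B_\gamma$. We orient every circle with $B_\gamma\ne\emptyset$ as follows.

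On the hyperboloid:
\begin{itemize}
\item if the class of $\gamma$ in $H_1(\RR X;\ZZ)=\ZZ^2$ is not zero, we make it lexicographically positive;
\item otherwise, we require $\deg_p\gamma\equiv1 \bmod 4$, where $p$ is the first point of $\gamma$.
\end{itemize}

In the plane, call a circle \textit{rich} if it is even or contains at least three points of $B$. Two odd circles always meet, so their number $r$ satisfies $\binom r2\le\delta$. Hence $2r\le2\sqrt{2\delta}+2<|B|$, and some point of $B$ lies on a rich circle. Let $p^*$ be the smallest such point. The rules are:
\begin{itemize}
\item if $\gamma$ is even, we require $\deg_p\gamma\equiv1\bmod4$, where $p$ is the first point of $\gamma$;
\item if $\gamma$ is odd and $|B_\gamma|=1$, we require $\deg_{p^*}\gamma\equiv1\bmod4$;
\item if $\gamma$ is odd and $|B_\gamma|\ge2$, let $p<p'$ be the two smallest points of $B_\gamma$. Exactly one of the two arcs of $\gamma$ between them forms a contractible loop with the segment $[p,p']\subset\RR^2$. We orient this arc from $p$ to $p'$.
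\end{itemize}

We also need correction terms $\kappa_p\in\FF_2$ for $p\in B$. They are zero unless $X$ is the plane and $p$ lies on an odd circle $\gamma$ with exactly two points of $B$, say $B_\gamma=\{p,q\}$. In this case
\begin{equation}\label{kappa}
\kappa_p=\sum_{\gamma'}\left\lfloor \tfrac12\deg_q\gamma'\right\rfloor \bmod 2,
\end{equation}
where the sum runs over the circles $\gamma'\neq\gamma$ such that $q$ would become $p^*$ if it were transferred from $B_\gamma$ to $B_{\gamma'}$. If such a $\gamma'$ is even, the summand does not depend on its orientation. If it is odd, then $|B_{\gamma'}|\ge2$ and it has been oriented above.

\begin{defi}
Let $f$ be a real equation of a $B$-regular curve. The matrix $\tau_B(f)$, with entries in $\FF_2$ indexed by $B\times B$, is defined as follows.
\begin{itemize}
\item The entry $(p,p)$ is $\kappa_p$ if the tangent vector $(-\partial_yf,\partial_xf)$ at $p$ agrees with the orientation of the circle through $p$, and $\kappa_p+1$ otherwise.
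\item For $p\ne p'$, the entry $(p,p')$ is $1$ if $p$ and $p'$ lie on the same circle, and $p$ comes before $p'$ when this oriented circle is traversed starting with its first point. Otherwise it is $0$.
\end{itemize}
\end{defi}

The orientations and corrections depend only on the curve. Denoting by $I$ the identity matrix, we thus have
\begin{equation}\label{odd}
\tau_B(-f)=\tau_B(f)+I.
\end{equation}

\subsection{Enumeration of real curves}

Choose disjoint blocks $B_1,\dots,B_\delta$. We put $Q_k=B_1\cup\dots\cup B_k$ and $\tau_k=\tau_{B_k}$. Let $U_k$ be the set of real $k$-nodal curves of $\Lambda_{Q_k}$ which are non-singular at the points of $Q_k$.

Let $f$ be an equation of a curve of $U_k$, and let $z$ be one of its real nodes. By Lemma \ref{local} below, the real curves of $\Lambda_{Q_k}$ close to it, in which $z$ is smoothed and the other nodes persist, form two open half-spaces. We choose an equation $f_z^+$ in one of them and $f_z^-$ in the other, both close to $f$.

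\begin{defi}\label{def mu}
We put $\mu_0=1$, and for an equation $f$ of a curve of $U_k$,
$$\mu_k(f)=\sum_{z}\ \sum_{\pm}\ \mu_{k-1}(f_z^\pm)\otimes\tau_k(f_z^\pm)\ \in\ \mathrm{End}\left(\FF_2^{B_1}\otimes\dots\otimes\FF_2^{B_k}\right),$$
where $z$ runs over the real nodes of the curve.
\end{defi}

We will see that $\mu_k(f)$ does not depend on the choices made, and depends only on the curve $C$ defined by $f$. We call $\mu(C)=\mu_\delta(f)$ the \textit{multiplicity} of a real curve $C\in\C(\omega)$.

\begin{thm}\label{identity}
For any disjoint blocks $B_1,\dots,B_\delta$, one has
$$\sum\mu(C)=I,$$
the sum being over the real curves of $\C(\omega)$. Moreover, $\mu(C)=0$ unless all nodes of $C$ are hyperbolic.
\end{thm}

Theorem \ref{identity} follows from Lemma \ref{vanish} and Proposition \ref{cycle} in section \ref{proofs}.

\begin{exa}
Take $D=(1,1)$, $\delta=1$ and $B_1=\omega=\{p,p'\}$. Each of the two curves of $\C(\omega)$ consists of a vertical fiber through one point and a horizontal fiber through the other. Its two smoothings are circles of classes $(1,1)$ and $(1,-1)$. They run in the same direction along the horizontal fiber, and in opposite directions along the vertical one. So the two multiplicities are
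$\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right)$.
\end{exa}

For a suitable choice of blocks, all multiplicities have small rank. This gives our second main statement.

\begin{thm}\label{bound}
Let $s$ be the number of real points of $\omega$. Assume that $s\ge\delta$ if $X$ is the hyperboloid, and that $s\ge12\,\delta^{3/2}$ if $X$ is the plane. Then the number of real curves in $\C(\omega)$ with $\delta$ hyperbolic nodes is positive, and is at least
$$\left(\frac{s}{108\sqrt{\delta D^2}}\right)^{\delta}.$$
\end{thm}

Theorem \ref{bound} is proved in section \ref{rank}.

\begin{exa}
A curve of bidegree $(1,b)$ in $\C(\omega)$ contains $\delta$ fibers, each through a point of $\omega$. If its nodes are hyperbolic, these points are real. Hence the condition $s\ge\delta$ cannot be weakened in general.
\end{exa}

\section{Severi varieties through generic points}\label{severi}

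\subsection{Local structure}
In this subsection $D$ may be any non-zero effective class. Let $V_k\subset|D|$ be the set of $k$-nodal curves, and put $V_k(Q)=V_k\cap\Lambda_Q$. We use the following classical facts.

\begin{itemize}
\item The nodes of a nodal curve can be smoothed independently in $|D|$. In particular $V_k$ is smooth of codimension $k$. Equivalently $\dim V_k=-K\cdot D+g-1$, where $1-g$ is the holomorphic Euler characteristic of the normalization.
\item The reduced curves of cogenus $k$ which are not nodal form a set of codimension at least $k+1$.
\end{itemize}

See \cite[Propositions 2.1 and 2.2]{CH} for the plane, and \cite{Vak} and \cite[Corollary 4.6]{DS} for the hyperboloid. The reducible case follows from the irreducible one, since $\mathrm{Aut}(X)$ acts transitively.

\begin{lemma}\label{dim}
Let $Z\subset|D|$ be a constructible set defined over $\overline\QQ$, and let $Q\subset\omega$. Then $\dim (Z\cap\Lambda_Q)\le\dim Z-|Q|$. The curves of $Z\cap\Lambda_Q$ whose reduction is singular at $i$ points of $Q$ form a set of dimension at most $\dim Z-|Q|-i$.
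\end{lemma}
\begin{proof}
Curves of $Z$ with $|Q|$ marked points, $i$ of which are singular points of the reduction, depend on at most $\dim Z+|Q|-i$ parameters. Take the fiber over $Q$, which is a generic point of $X^{|Q|}$.
\end{proof}

\begin{lemma}\label{local}
Let $Q\subset\omega$ and $C\in V_k(Q)$.
\begin{enumerate}
\item If no node of $C$ is in $Q$, there are local coordinates $t_1,t_2,\dots$ on $\Lambda_Q$ at $C$ such that the $i$-th node persists exactly on $\{t_i=0\}$.
\item Suppose that exactly one node $q$ of $C$ is in $Q$. Then $V_k(Q)$ is near $C$ the union of two smooth sheets of dimension $\dim\Lambda_Q-k$, according to which branch of the node passes through $q$. On each sheet, the value at $q$ of a local equation of the other branch has a non-zero differential.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widetilde V$ be the smooth variety of curves of $V_k$ with points $(x_p)_{p\in Q}$ marked on the normalization. Let $\widetilde V'\subset \widetilde V$ be the smooth hypersurface where $x_q$ is mapped to a node. Both evaluation maps to $X^{|Q|}$ are defined over $\QQ$. By generic smoothness, $Q$ is a regular value of both.

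In case (1), this means that $\Lambda_Q$ is transverse to $V_k$ at $C$. In case (2), the sheets are the germs of the fiber of $\widetilde V$ at the two points above $C$, and they are transverse to $\widetilde V'$.
\end{proof}

If $Q$ and $C$ are real, the coordinate $t_i$ of a real node can be chosen real.

\subsection{Degenerations in codimension one}

\begin{prop}\label{types}
Let $Q\subset\omega$ and $e=\dim\Lambda_Q-k$. Outside an algebraic subset of dimension at most $e-2$, every curve $C$ in the closure of $V_k(Q)$ is of one of the following types.
\begin{enumerate}
\item[(a)] It is reduced of cogenus $k$, and non-singular at the points of $Q$.
\item[(b)] It is $k$-nodal, with exactly one node in $Q$.
\item[(c)] It is $(k+1)$-nodal, with no node in $Q$.
\item[(d)] It is equal to $2F+C'$, where $F$ is a fiber and $F+C'$ is nodal with no node in $Q$. Moreover, every curve of $V_k$ close to $C$ is $F_1+F_2+C''$, where $F_1,F_2$ are fibers close to $F$, and $C''$ is close to $C'$ and has as many nodes.
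\end{enumerate}
\end{prop}
\begin{proof}
A reduced curve in $\overline V_k$ has cogenus at least $k$. For such curves, the statement follows from the facts recalled above and Lemma \ref{dim}.

Let $C=\sum m_iC_i\in\overline V_k$ be non-reduced. Denote by $g_i$ the geometric genus of $C_i$, and put $\nu_i=-K\cdot C_i+g_i-1$. Then $\nu_i\ge1$, with equality only for a fiber. Take any holomorphic arc in $V_k$ converging to $C$. After a base change, the normalizations converge to a disjoint union of non-constant stable maps.

For such a connected stable map of arithmetic genus $h$, whose non-contracted components have geometric genera $h_j$, one has $h-1\ge\sum(h_j-1)$. By stability, equality holds only if the source is smooth. Together with the Riemann--Hurwitz formula, this gives
$$\dim V_k\ge\sum m_i\nu_i,$$
with equality only if the limit is a smooth curve, unramified over the normalizations of the $C_i$.

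On the other hand, curves with the same numerical data as $C$ depend on at most $\sum\nu_i$ parameters. They can fill a divisor of $\overline V_k$ only if $\sum(m_i-1)\nu_i=1$ and equality holds above. Then $C=2F+C'$ with $F+C'$ reduced. For every arc, the limit consists of two copies of $F$ and of the normalization of $C'$. This proves the description of nearby curves in (d). A general such $F+C'$ is nodal, and we conclude with Lemma \ref{dim}.
\end{proof}

\section{Proof of Theorems \ref{identity} and \ref{bound}}\label{proofs}

\subsection{Variation of the matrices}
We fix a block $B$, and follow $\tau_B$ through the degenerations of types (a), (b) and (c).

\begin{lemma}\label{constant}
The matrix $\tau_B$ is locally constant along any real analytic arc of equations of $B$-regular curves of constant cogenus.
\end{lemma}
\begin{proof}
By Teissier's theorem \cite{Tei}, normalizing the total space of the complexified family gives a smooth family, whose fibers are the normalizations of the curves. Its real part is a proper submersion onto the interval. So the circles vary continuously, and no arc sweeps across a point of $B$. All data entering the definition of $\tau_B$ are therefore constant.
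\end{proof}

By induction on $k$, Lemmas \ref{local} and \ref{constant} show that $\mu_k(f)$ does not depend on the choice of the $f_z^\pm$, and is a locally constant function of $f$.

Consider now a real curve as in Lemma \ref{local}(2), with $k\le\delta$ and $B\subset Q$, and suppose that $q\in B$ is a hyperbolic node. The curves singular at $q$ divide the real part of each sheet into two halves.

\begin{lemma}\label{four}
The values of $\tau_B$ on the four half-sheets add up to zero.
\end{lemma}
\begin{proof}
Near $q$ write $f=f_1f_2$. Let $\gamma_i$ be the circle containing the branch $f_i=0$, and call sheet $i$ the one where $f_i(q)=0$. We have to show that $\tau_B$ has the same jump on both sheets.

Along one sheet, the homology classes of the circles, the sets $B_\gamma$, their positions on the circles, and $p^*$ do not change. On sheet $1$, exactly two things happen when $f_2(q)$ changes sign: the covector $df(q)=f_2(q)\,df_1(q)$ is reversed, and an arc of $\gamma_2$ sweeps across $q$. The first one changes the entry $(q,q)$, and does so on sheet $2$ as well. It remains to compare the effects of the sweeping arcs.

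Suppose that $\gamma_1=\gamma_2=\gamma$. The only possible effect is to reverse $\gamma$. In the plane, this happens if and only if $\gamma$ is even with first point $q$, and no correction term is then affected. On the hyperboloid, it happens if and only if $\gamma$ is null-homologous with first point $q$, and the node lifts to a double point in the universal cover. These conditions are the same on both sheets. Reversing $\gamma$ changes the diagonal entries of the points of $B_\gamma$, and the entries $(p,p')$ where $p\ne p'$ are points of $B_\gamma$ other than the first. This depends only on the set $B_\gamma$, which is the same on both sheets.

Suppose that $\gamma_1\ne\gamma_2$. On the hyperboloid there is no effect. In the plane, let $(H_i)$ be the condition that $\gamma_i$ is odd, contains exactly one point $p_i$ of $B\setminus\{q\}$, and that $q=p^*$ on sheet $3-i$. On sheet $1$, the number $\deg_q\gamma_2$ jumps by $\pm2$, and it is used in two places. It orients $\gamma_2$ exactly when $(H_2)$ holds, and then the entry $(p_2,p_2)$ changes. It occurs in a sum (\ref{kappa}) exactly when $(H_1)$ holds, and then the entry $(p_1,p_1)$ changes. This description is symmetric in the two sheets.
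\end{proof}

Let $C$ be a nodal $B$-regular curve. We divide the points of $B$ lying on a given edge into at most three \textit{groups}: the smallest one, the points on one side of it, and the points on the other side. In the plane there is at most one free odd circle. If it contains one or two points of $B$, each of them also forms a group. Let $W_B(C)\subset\FF_2^B$ be the span of the characteristic vectors of the groups. If $l$ edges meet $B$, then
\begin{equation}\label{dimW}
\dim W_B(C)\le3l+2.
\end{equation}
We identify matrices with elements of $\FF_2^B\otimes\FF_2^B$.

\begin{lemma}\label{smoothing}
Let $f$ be an equation of $C$, and let $f'$ be a real equation close to $f$ and vanishing on $B$. Then
$$\tau_B(f')-\tau_B(f)\in W_B(C)\otimes W_B(C).$$
Moreover, $\tau_B(f')$ depends only on which hyperbolic nodes are smoothed, and in which way.
\end{lemma}
\begin{proof}
The circles of the new curve are the free circles of $C$, circles obtained by regluing the edges of $C$, and small ovals born at isolated nodes. The ovals contain no point of $B$ and contribute zero to (\ref{kappa}). This gives the last assertion. Rows and columns of points which belong to no group do not change.

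The first point of a non-free circle is the smallest point on one of its edges, so it forms a group by itself. Hence every group is an interval in the order in which its circle is traversed. For distinct groups $G$ and $G'$, both matrices are therefore constant on $G\times G'$.

If $|G|\ge2$, the edge containing $G$ has at least three points of $B$, so $\kappa_p=0$ for $p\in G$. The two matrices then agree on $G\times G$ if this edge is oriented in the same way in both curves. Otherwise they differ in all entries of $G\times G$. In every case the difference is constant on each product of two groups.
\end{proof}

\begin{lemma}\label{vanish}
The function $\mu_k$ vanishes on curves having a node which is not hyperbolic.
\end{lemma}
\begin{proof}
Let $z$ be such a node. By induction, all terms of Definition \ref{def mu} in which $z$ persists are zero. If $z$ is not real, there is no other term. If $z$ is isolated, expand the two remaining terms completely as sums of tensor products of matrices $\tau_j$. By Lemma \ref{smoothing} the two expansions agree term by term, so they cancel.
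\end{proof}

\subsection{From multiplicities to cycles}

Let $Q$ be invariant under conjugation, with $Q_k\subset Q\subset\omega$. We use chains of a semialgebraic triangulation of the projective space $\RR\Lambda_Q$, compatible with the real parts of all the sets in Proposition \ref{types}. The open simplices of codimension $k$ in the closure of $\RR V_k(Q)$ consist of $k$-nodal curves with no node in $Q$. With coefficients in an $\FF_2$-vector space $A$, each homology group of $\RR\Lambda_Q$, from degree $0$ to the top degree, is canonically $A$.

\begin{prop}\label{cycle}
Let $0\le k\le\delta$. Then $\mu_k(-f)=\mu_k(f)$. For every $Q$ as above, the chain $Y_k(Q)$ obtained by weighting $\RR V_k(Q)$ with $\mu_k$ is a cycle, and its homology class is $I$.
\end{prop}

For $k=\delta$ and $Q=\omega$, this is the formula of Theorem \ref{identity}.

\begin{proof}
For $k=0$ we get the fundamental cycle. Assume the statement for $k-1$ and all $Q$. The vanishing of $\partial Y_{k-1}(Q_k)$ along $U_k$ reads
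\begin{equation}\label{balance}
\sum_z\sum_\pm\mu_{k-1}(f_z^\pm)=0.
\end{equation}
Combined with (\ref{odd}), it gives $\mu_k(-f)=\mu_k(f)$.

Now fix $Q\supset Q_k$ and put $e=\dim\Lambda_Q-k+1\ge1$. Let $\pi:S\to\RR\Lambda_Q$ be the double covering by the sphere of real equations up to positive scalars, with the lifted triangulation. Let $\Gamma$ be the $e$-chain $\pi^{-1}(\RR V_{k-1}(Q))$ weighted by $\mu_{k-1}\otimes\tau_k$. By (\ref{odd}),
$$\pi_*\Gamma=Y_{k-1}(Q)\otimes I.$$
We claim that $\partial\Gamma=\mathrm{tr}\,Y_k(Q)$, where $\mathrm{tr}$ sends a simplex to the sum of its two lifts.

Let $\sigma$ be a face of dimension $e-1$ of a simplex of $\Gamma$, let $f$ be an interior point of $\sigma$, and let $C$ be its curve. Note that if $\tau_k$ takes the same value on all simplices of $\Gamma$ adjacent to $\sigma$, then $\sigma$ has coefficient zero in $\partial\Gamma$, because $Y_{k-1}(Q)$ is a cycle. We go through the types of Proposition \ref{types}, applied to $V_{k-1}(Q)$.

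\smallskip
\textit{Type} (a). Each adjacent simplex contains a real analytic arc ending at $f$. By Lemma \ref{constant}, $\tau_k$ equals $\tau_k(f)$ on all of them, and the coefficient is zero.

\smallskip
\textit{Type} (b). The node $q\in Q$ is real. It is hyperbolic, since otherwise all nearby real curves of $V_{k-1}(Q)$ would be singular at $q$. If $q\notin B_k$, then $C$ is $B_k$-regular and we argue as for type (a). If $q\in B_k$, then $q\notin Q_{k-1}$ because the blocks are disjoint. So $C\in U_{k-1}$, and $\mu_{k-1}$ is constant near $C$. The coefficient is zero by Lemma \ref{four}.

\smallskip
\textit{Type} (c). By Lemma \ref{local}(1), the adjacent simplices correspond to the $f_z^\pm$. The coefficient is $\mu_k(f)$ by definition.

\smallskip
\textit{Type} (d). Here $X$ is the hyperboloid, so $\tau_k$ only involves the circles meeting $B_k$. If $F\cap B_k=\emptyset$, these are circles of $C''$. Then $\tau_k$ is constant on the adjacent simplices, and the coefficient is zero.

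Otherwise $F$ meets $Q$ in a single point $q\in B_k$. Put $Q'=Q\setminus\{q\}$, which contains $Q_{k-1}$. Near $C$, the closure of $\RR V_{k-1}(Q')$ is the manifold of real curves $F_1+F_2+C''$, where $C''$ contains $Q'$ and the pair of fibers is unconstrained. The hypersurface $F_1=F_2$ divides it into two halves, one where the fibers are real and one where they are conjugate. Since $Y_{k-1}(Q')$ is a cycle, $\mu_{k-1}$ takes the same value on both. As $F\cdot C'=F\cdot D>0$, curves of the second half have non-real nodes, so this value is zero by Lemma \ref{vanish}. The simplices adjacent to $\sigma$ lie over the first half near $f$, hence have weight zero.

\smallskip
The claim is proved. As $\mathrm{tr}$ is an injective chain map, $Y_k(Q)$ is a cycle. Its class is the image of the class of $Y_{k-1}(Q)\otimes I$ under the connecting homomorphism of the exact sequence
$$0\longrightarrow C_*(\RR\Lambda_Q)\overset{\mathrm{tr}}{\longrightarrow}C_*(S)\overset{\pi_*}{\longrightarrow}C_*(\RR\Lambda_Q)\longrightarrow0.$$
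This homomorphism sends the generator of $H_e(\RR\Lambda_Q;\FF_2)$ to the generator of $H_{e-1}(\RR\Lambda_Q;\FF_2)$. So the class of $Y_k(Q)$ is $I\otimes I=I$.
\end{proof}

\subsection{Ranks}\label{rank}

\begin{lemma}\label{rk}
For every real curve $C\in\C(\omega)$, the rank of $\mu(C)$ is at most $\prod_k\dim W_{B_k}(C)$.
\end{lemma}
\begin{proof}
Let $f$ be an equation of $C$, and put $W_k=W_{B_k}(C)$. Let $f'$ be an equation, close to $f$, of a real $k$-nodal curve of $\Lambda_\omega$. By (\ref{balance}), we may subtract the fixed matrix $\tau_k(f)$ from the last factor of each term defining $\mu_k(f')$. By Lemma \ref{smoothing} and induction on $k$, we get $\mu_k(f')\in\bigotimes_{j\le k}(W_j\otimes W_j)$. For $k=\delta$, this shows that the image of $\mu(C)$ lies in $W_1\otimes\dots\otimes W_\delta$.
\end{proof}

We now choose blocks which meet few edges on average. The next lemma is the polynomial partition of \cite{GK}, adapted to the class $D$.

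\begin{lemma}\label{partition}
Suppose that $\omega$ has $s\ge2\delta$ real points. There are $\delta$ disjoint sets of $\lfloor s/2\delta\rfloor$ real points of $\omega$, and a real curve $Z$, possibly empty, avoiding these points, such that $Z\cdot D\le7\sqrt{\delta D^2}$ and no connected component of $\RR X\setminus Z$ meets two of the sets.
\end{lemma}
\begin{proof}
For $i\ge1$, let $E_i$ be the degree $\lfloor\sqrt{2i}\rfloor$ in the plane, and the bidegree $(\lfloor\sqrt{ia/b}\rfloor,\lfloor\sqrt{ib/a}\rfloor)$ on the hyperboloid. Then $E_i\cdot D\le\sqrt{2iD^2}$, and we can choose $i+1$ monomials of (bi)degree at most $E_i$, one of which is $1$.

Given $i$ disjoint sets of real points of $\omega$, the ham sandwich theorem in $\RR^i$ provides a non-zero combination of these monomials which is positive on at most half of each set, and negative on at most half of each set (see \cite[Section 2.2]{KMS}). By genericity it vanishes at no more than $i$ points of $\omega$, and these impose independent conditions. After a perturbation, it vanishes at none of them, and splits each set of size $m$ into two parts of size at least $\lfloor m/2\rfloor$.

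Let $\delta\le2^j<2\delta$. Starting with the set of all real points, we apply this for $i=1,2,4,\dots,2^{j-1}$. We obtain $2^j$ sets of size at least $\lfloor s/2\delta\rfloor$, distinguished by the signs of $j$ polynomials. Let $Z$ be the union of the zeros and poles in $X$ of these polynomials. Then
$$Z\cdot D\le\sqrt{2D^2}\,\frac{\sqrt{2\delta}}{\sqrt2-1}+\sqrt{2\delta D^2}\le7\sqrt{\delta D^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
On the hyperboloid, Theorem \ref{identity} with blocks of one point gives at least one curve. This is all there is to prove if $s<2\delta$. So assume $s\ge2\delta$, and take as blocks the sets of Lemma \ref{partition}. Their size $m$ is at least $s/4\delta$. In the plane $m\ge6\sqrt\delta-1\ge5\sqrt\delta$, as required.

Let $C\in\C(\omega)$ be real. An edge which meets $l\ge1$ blocks is not contained in $Z$, and meets $Z$ at least $l-1$ times. By B\'ezout's theorem, there are at most $2\delta+Z\cdot D$ pairs formed by an edge and a block which meet. A reduced curve has at most $D^2/2$ nodes, so (\ref{dimW}) gives
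$$\sum_k\dim W_{B_k}(C)\le8\delta+21\sqrt{\delta D^2}\le27\sqrt{\delta D^2}.$$
By Lemma \ref{rk} and the inequality of arithmetic and geometric means, $\mu(C)$ has rank at most $(27\sqrt{D^2/\delta})^\delta$. By Theorem \ref{identity}, the multiplicities of the curves with $\delta$ hyperbolic nodes add up to a matrix of rank $m^\delta\ge(s/4\delta)^\delta$. The theorem follows.
\end{proof}

\section{Some applications}\label{appl}

In this section all points of $\omega$ are real.

\subsection{The square root of the Severi degree}

\begin{lemma}\label{upper}
For $\delta\ge1$, one has $N^\delta(D)\le(3D^2)^\delta/\delta!\le(9D^2/\delta)^\delta$.
\end{lemma}
\begin{proof}
Let $J$ be the bundle of $1$-jets of sections of $\mathcal O_X(D)$. It is globally generated, since $D$ is very ample. On $X^\delta\times\Lambda_\omega$, the sum over the $\delta$ factors of the bundles $J\boxtimes\mathcal O(1)$ has a tautological section, and each curve of $\C(\omega)$ gives $\delta!$ isolated zeros of it. The other components of the zero scheme contribute non-negatively to the top Chern number \cite[Theorem 12.1]{Ful}. This number is $c_2(J)^\delta$, and $c_2(J)=3D^2+2K\cdot D+c_2(X)\le3D^2$.
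\end{proof}

\begin{thm}\label{sqrt}
Assume that $1\le\delta\le ab/2$ on the hyperboloid, or that $1\le\delta\le d^{4/3}/14$ in the plane. Then
$$R^\delta(D,\omega)\ \ge\ \left(\frac{D^2}{432^2\,\delta}\right)^{\delta/2}\ \ge\ 1296^{-\delta}\sqrt{N^\delta(D)}.$$
In particular $R^\delta(D,\omega)\ge N^\delta(D)^{\frac12-o(1)}$ as $\delta/D^2\to0$, uniformly in $\omega$. The same bounds hold for the number of real curves with only hyperbolic nodes.
\end{thm}
\begin{proof}
We have $s=\dim|D|-\delta\ge D^2/4$. So Theorem \ref{bound} applies and gives the first inequality. The rest follows from Lemma \ref{upper}.
\end{proof}

These curves do not come from combining curves of small degree. Many of them differ only in one irreducible component.

\begin{cor}\label{irr}
Let $D=(d,d)$ and $1\le\delta=o(d^2)$. One can remove at most $8\delta^2/d^2$ points from $\omega$ so that the following holds. For some bidegree and genus, the irreducible nodal curves through the remaining points are finite in number, and at least $N^\delta(D)^{\frac12-o(1)}$ of them are real.
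\end{cor}
\begin{proof}
Put $h=2\delta/d$. If $C\in\C(\omega)$ contains a curve of bidegree $(u,v)$ with $u+v\le d$, then $\delta\ge d(u+v)-2uv\ge d(u+v)/2$, so $u+v\le h$. The components of $C$ cannot all have total degree at most $h$, since some union of them would then have total degree in $(h,2h]$. Hence $C$ is the union of an irreducible curve and of a residual curve of total degree at most $h$.

The residual curve is empty if $h<1$. Otherwise it contains at most $2h^2$ points of $\omega$, and it is one of the curves counted by a Severi degree for these points. By Lemma \ref{upper}, the number of possible residual curves is $\exp O(h^2\log(d/h))=e^{o(\delta)}$. Take the one which occurs most often among real curves, and remove its points.
\end{proof}

\subsection{Any number of nodes}

\begin{thm}\label{power}
There is an absolute constant $c>0$ such that for every bidegree $D$, every $\delta\ge0$ and every generic configuration $\omega$ of real points of the hyperboloid,
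$$R^\delta(D,\omega)\ge\tfrac12\,N^\delta(D)^c.$$
\end{thm}

When $\delta$ is comparable to $ab$, we get enough real curves by taking unions, and we bound the complex count with floor diagrams.

Put $t=ab-\delta$, so that $0\le t\le ab$ and $\omega$ has $n=a+b+t$ points. We write $N(a,b,t)$ for the Severi degree, and $R(a,b,t)$ for the minimum of $R^\delta(D,\omega)$ over generic configurations of real points. Two curves counted for complementary subsets of $\omega$ meet transversally, by genericity. So their union is counted for $\omega$, and the triples $(a,b,t)$ add up. A fiber has $t=0$. Any other irreducible curve, of genus $g$, has $t=a+b-1+g\ge\max(a,b)$.

\begin{lemma}\label{exist}
One has $R(a,b,t)\ge1$ for $0\le t\le ab$.
\end{lemma}
\begin{proof}
If $t=0$, take fibers. Otherwise let $b'=\lceil t/a\rceil$. The curves of type $(a,b',t)$ have $ab'-t<a$ nodes, so Theorem \ref{bound} gives a real one if this number is positive. If it is zero, the unique curve is real. Add $b-b'$ fibers.
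\end{proof}

\begin{lemma}\label{floor}
Let $t\ge1$ and $\rho=ab/t$. The number $N^*(a,b,t)$ of curves of $\C(\omega)$ containing no fiber is at most $(2\rho)^{12t}$, and is zero unless $a,b\le t$.
\end{lemma}
\begin{proof}
The last assertion is clear, and we may assume $n\le3t$. Apply \cite[Theorem 3.6]{BM} to each component. Then $N^*$ is a sum over possibly disconnected marked floor diagrams. These are weighted oriented graphs with $b$ vertices, or floors, of divergence zero, with $a$ edges of weight $1$ coming from $-\infty$ and $a$ going to $+\infty$. Floors and edges are labelled increasingly by $1,\dots,n$. A diagram counts for the product of the squares of the weights of its edges.

Order the floors by their labels, and regard $\pm\infty$ as two more floors. A diagram is determined by the set of labels of its floors, and by a triple $(w,i,j)$ of positive integers for every other label. Here $w$ is the weight of the edge, which joins the $i$-th floor below its label to the $j$-th floor above. This edge crosses $i+j-1$ of the $b+1$ gaps between floors, and the total weight across each gap is $a$. Hence the sum of $w(i+j-1)$ over all edges is $a(b+1)\le2\rho t$.

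For $\lambda>0$ one has $\sum_ww^2e^{-\lambda w}=\cosh(\lambda/2)/4\sinh^3(\lambda/2)\le2/\lambda^3$. Therefore
$$\sum_{w,i,j}w^2e^{-w(i+j-1)/\rho}\le\sum_{l\ge1}l\cdot\frac{2\rho^3}{l^3}\le4\rho^3.$$
It follows that $N^*\le2^n\,e^{2t}\,(4\rho^3)^n\le(2\rho)^{12t}$.
\end{proof}

\begin{lemma}\label{unions}
For every $\eta>0$ there is $c_1>0$ such that $2R(a,b,t)\ge(2\rho)^{c_1t}$ whenever $a,b\le t\le(1-\eta)ab$, where $\rho=ab/t$.
\end{lemma}
\begin{proof}
Assume $a\le b$ and put $\varepsilon=\min(\eta/4,1/20)$. Let $u,k\ge0$ and $v\ge1$ be integers, put $l=uv+u+v$, and suppose that
$$ku\le2\varepsilon a,\qquad kv\le2\varepsilon b,\qquad kl\le t/2.$$
Choose successively $k$ disjoint sets of $l$ points of $\omega$. Each lies on a unique curve of bidegree $(u,v)$, which is real and smooth. As $0\le t-kuv\le(a-ku)(b-kv)$, Lemma \ref{exist} completes their union to a real curve of $\C(\omega)$. A curve has at most $b/v$ components of bidegree $(u,v)$, so
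\begin{equation}\label{split}
R(a,b,t)\ge\left(\frac vb\left(\frac{n-kl}{l}\right)^{l}\right)^k.
\end{equation}
The three conditions above hold in each of the following cases.

If $\rho\le\varepsilon a$, take $u=\lfloor\varepsilon a/\rho\rfloor$, $v=\lfloor\varepsilon b/\rho\rfloor$ and $k=\lceil\rho\rceil$. Then $\varepsilon^2t/4\rho\le uv\le\varepsilon^2t/\rho$ and $l\le3uv$. So $(n-kl)/l\ge\rho/6\varepsilon^2\ge2\rho/\varepsilon\ge b/v$, and (\ref{split}) gives $R\ge(2\rho)^{k(l-1)}\ge(2\rho)^{\varepsilon^2t/4}$.

In the remaining cases $b\le t<b/\varepsilon$ and $\rho\le a$. If $a\ge1/\varepsilon$, take $u=1$, $v=\lfloor b/a\rfloor$ and $k=\lfloor\varepsilon a\rfloor$. Then $(n-kl)/l\ge a/3$ and $b/v\le2a\le(a/3)^2$. So $R\ge(a/3)^{kv}\ge(2\rho)^{\varepsilon^2t/8}$.

If $a<1/\varepsilon$, take $(u,v)=(0,1)$ and $k=\lfloor\varepsilon b\rfloor$. Then $R\ge(3/2)^k$, so $2R\ge(3/2)^{\varepsilon^2t}$. This suffices because $\rho<1/\varepsilon$.
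\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
Assume $a\le b$ and $\delta\ge1$, and write $N=N(a,b,t)$ and $R=R(a,b,t)$. Put $\eta=10^{-12}$. If $\delta\le\eta ab$, then $R\ge N^{1/4}$ by Theorem \ref{sqrt} and Lemma \ref{upper}. If $a=1$ or $t\le1$, every component of a curve of $\C(\omega)$ is determined linearly by the points it contains, and $R=N$.

In all other cases put $a_0=\min(a,t)$, $b_0=\min(b,t)$ and $\rho=a_0b_0/t$. Then $t\le(1-\eta)a_0b_0$. Adding fixed fibers to the curves of Lemma \ref{unions}, we get
\begin{equation}\label{low1}
2R\ge(2\rho)^{c_1t}.
\end{equation}

Let $M=n!/(a!\,b!\,t!)$. Choose the points of the $a-a_0$ and $b-b_0$ added fibers in all possible ways, and complete by Lemma \ref{exist}. Each curve is obtained at most $\binom a{a_0}\binom b{b_0}$ times. Thus
\begin{equation}\label{low2}
R\ge M\,\frac{a_0!\,b_0!\,t!}{(a_0+b_0+t)!}\ge27^{-t}M\ge(2\rho)^{-5t}M.
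\end{equation}

On the other hand, removing all fibers from the curves of $\C(\omega)$ and using Lemma \ref{floor}, we get
\begin{align*}
N&=\sum_{a'\le a_0,\ b'\le b_0}\frac{n!\;N^*(a',b',t)}{(a-a')!\,(b-b')!\,(a'+b'+t)!}\\
&\le M(2\rho)^{12t}\sum_{a',b'\le t}\binom a{a'}\binom b{b'}\ \le\ M^3(2\rho)^{12t},
\end{align*}
since $\sum_{a'\le t}\binom a{a'}\le\binom{a+t}t\le M$, and likewise for $b$. By (\ref{low2}) and (\ref{low1}),
$$N\le R^3(2\rho)^{27t}\le(2R)^{3+27/c_1}.\qedhere$$
\end{proof}

\section{Further questions}\label{further}

We have not proved that every generic configuration of real points lies on a real \textit{irreducible} curve of each genus. The curves of $\C(\omega)$ are automatically irreducible if $\delta<\min(a,b)$, or if $\delta<d-1$ in the plane. For larger $\delta$, Corollary \ref{irr} gives irreducible curves only through most of the points, and the curves used in Lemma \ref{unions} are reducible.

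The restriction $\delta\le d^{4/3}/14$ in the plane has a single source: a block must have more than twice as many points as there are odd circles. We expect Theorem \ref{power} to hold in the plane as well.

Finally, we do not know whether the exponent $\frac12$ in Theorem \ref{sqrt} can be replaced by $1$, as it can for rational curves \cite{IKS2}.

\end{document}
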